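\documentclass[12pt,twoside]{article}
\usepackage{amssymb,latexsym,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\tr}{{}^t\!}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\bs}{\backslash}
\newcommand{\ve}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof :} }

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{subsection}

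\begin{document}
\title{\bf Counting Real Conjugacy Classes in the Siegel Modular Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vskip-1.2cm
{\renewcommand{\thefootnote}{}
\footnotetext{2020 Mathematics Subject Classification 11N45 (primary), 20E45, 20G30, 22E40 (secondary).}
\footnotetext{Keywords : Real Elements, Reciprocal Geodesics, Symplectic Groups, Symmetric Varieties.}}

\begin{abstract}
Let $\Gamma=Sp_{2n}(\ZZ)$. A conjugacy class of $\Gamma$ is {\bf real} if it is closed under inversion.
For $n=1$, Sarnak showed that the number of real hyperbolic classes of positive trace at most $X$ is asymptotic to $3X/8$.
The known extensions of his theorem concern groups acting on negatively curved spaces.
We solve the counting problem for every $n$.
We prove that the number of real classes with a given separable characteristic polynomial has a finite mean value, as the polynomial runs over an expanding region.
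The mean value is $\prod_{j=1}^n L_j^2/\zeta(2j)$, multiplied by an explicit factor when $n$ is even, where $L_j$ is $\zeta(j)$ for even $j$ and $L(j,\chi_{-4})$ for odd $j$.
For instance, $Sp_4(\ZZ)$ has asymptotically $85X^3/1024$ real classes with distinct positive eigenvalues and trace at most $X$.
Finally, we prove that the corresponding reciprocal geodesics equidistribute in $\Gamma\bs Sp_{2n}(\RR)$.
For $n=1$ this was conjectured by Sarnak and proved by Erlandsson and Souto.
\end{abstract}

\section{Introduction}
Let $G=Sp_{2n}$ and let $\Gamma=G(\ZZ)$ be the Siegel modular group.
An element $\gamma\in\Gamma$, as well as its conjugacy class, is said to be {\bf real} if $\sigma\gamma\sigma^{-1}=\gamma^{-1}$ for some $\sigma\in\Gamma$.
The words reciprocal and reversible are also in use.
We say that $\gamma$ is {\bf strongly regular} if it has $2n$ distinct eigenvalues, so that its centralizer is a maximal torus of $G$.
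The characteristic polynomial of $\gamma$ has the form $z^ng_\gamma(z+z^{-1})$ for a unique monic polynomial $g_\gamma$ of degree $n$, the {\bf trace polynomial} of $\gamma$.

For $n=1$ the real hyperbolic classes correspond to the closed geodesics on the modular surface which coincide with their own reverses.
Sarnak (\cite{sa}, Theorem 2) proved that the number of those with trace at most $X$ is asymptotic to $\frac38X$, and he conjectured that they equidistribute.
Erlandsson and Souto \cite{es} proved this conjecture and extended both statements to lattices in $PSL_2(\RR)$.
Parkkonen and Paulin \cite{pp} treated products of two involutions acting on manifolds of pinched negative curvature and on trees.
Low-lying reciprocal geodesics are studied in \cite{bk} and the Picard modular group in \cite{dgm}.
All of this takes place in negative curvature.
Real integral matrices of larger size arise as reversible automorphisms of tori (see \cite{br}), but we know of no asymptotic formula for the number of real classes in an irreducible lattice of higher rank.

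In this paper, we obtain such a formula for $\Gamma$, for all $n$.
Let $\chi$ be the nontrivial character modulo $4$.
Put $L_j=\zeta(j)$ for even $j$, $L_j=L(j,\chi)$ for odd $j$, and
$$c_n=\prod_{j=1}^n\frac{L_j^2}{\zeta(2j)};\qquad c_1=\frac38,\quad c_2=\frac{15}{16},\quad c_3=\frac{14175}{16384}.$$
We prove that, as $g$ runs over the monic integral polynomials of degree $n$ in an expanding region, the mean number of real strongly regular classes with trace polynomial $g$ is $c_n$ when $n$ is odd.
When $n$ is even it is $c_n(1\pm4^{-n})$ or $c_n(1+2^{-n})^2$, according to the position of the roots of $g$ (Theorem~\ref{main}).
The classes are counted without weights, and there is no condition on the discriminant of $g$ beyond its being nonzero.
In particular, the number of real classes with distinct positive eigenvalues and trace at most $X$ is asymptotic to an explicit rational multiple of $X^{n(n+1)/2}$ (Corollary~\ref{bytrace}).
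Finally, we prove that the reciprocal geodesics attached to these classes equidistribute in $\Gamma\bs G(\RR)$, and in fact that almost all of them do so individually (Theorem~\ref{equi}).

We describe the method briefly.
An argument of Singh and Thakur \cite{st} shows that every element conjugating a strongly regular $\gamma$ to $\gamma^{-1}$ has square $-1$.
So we have to count pairs of integral complex structures, that is, orbits of arithmetic unitary groups on the integral points of a symmetric variety.
For this we combine Bhargava's averaging \cite{bh} with the counting theorems of \cite{drs}, \cite{em} and \cite{bo}.
This combination is due to Shankar, Siad and Swaminathan \cite{sss}, who applied it to thin families of cubic fields and of elliptic curves.
The counting theorems give nothing far out in the cusps of the unitary groups, whose rational rank can be as large as $[n/2]$.
The main new step is an estimate in the cusp which holds for all $n$ (Theorem~\ref{cusp}).
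We prove it by moving each integral point into the open orbit of a Borel subgroup, using an element of the Weyl group chosen according to the point.

{\bf Notation :} We put $d=n(n+1)/2$.
The form $\langle\ ,\ \rangle$ has the symplectic basis $e_1,\ldots,e_n,f_1,\ldots,f_n$, and $V_k$ is the span of $e_1,\ldots,e_k$.
We write $B=TU$ for the stabilizer in $G$ of the flag $V_1\subset\cdots\subset V_n$, with $T$ diagonal and $U$ unipotent.
For $a\in T$ we denote by $a_i$ the eigenvalue of $a$ on $e_i$.
The Lie algebra of $G$ is $\g$, and $J\in\Gamma$ is given by $Je_i=f_i$, $Jf_i=-e_i$.
The operator norm is $\|\cdot\|$ and the transpose of $x$ is $\tr x$.
The space of monic real polynomials of degree $n$ is $\cP$, with Lebesgue measure $dg$ on the coefficients.
For $X>0$ we put $(X\cdot g)(t)=X^ng(t/X)$; this multiplies roots by $X$ and volumes by $X^d$.
The numbers of real roots and of pairs of non-real roots of $g$ are $r=r(g)$ and $s=s(g)$.
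We put $\theta=2^{-n}$ for even $n$ and $\theta=0$ for odd $n$.
Implied constants may depend on $n$, on $\ve$ and on the test functions and compact sets under discussion.

\section{Reality in Symplectic Groups}
In this section we pass from real elements to pairs of complex structures, and we study such pairs over $\RR$.

\subsection{Pairs of Complex Structures}
Let $Y=\{\sigma\in G\mid\sigma^2=-1\}$.
Over $\CC$ this is the conjugacy class of $J$.
It is contained in $\g$, so for $\sigma\in Y$ the form $S_\sigma(v,w)=\langle v,\sigma w\rangle$ is symmetric.
Let $R$ be $\ZZ$, $\QQ$ or one of their completions, and let $\sigma\in Y(R)$.
Letting $i$ act as $\sigma$ makes $R^{2n}$ a module over $R\otimes\ZZ[i]$, with the unimodular hermitian form
$$h_\sigma(v,w)=S_\sigma(v,w)+i\langle v,w\rangle.$$
All unimodular alternating forms of rank $2n$ over $R$ are isomorphic.
Hence the $G(R)$-classes in $Y(R)$ correspond bijectively to the isometry classes of unimodular hermitian forms of rank $n$.
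The centralizer $H_\sigma$ of $\sigma$ in $G$ is the unitary group of $h_\sigma$.
The $G(\RR)$-class of $\sigma\in Y(\RR)$ is determined by the signature $(p,n-p)$ of $h_\sigma$, and we call $p=p(\sigma)$ the {\bf index} of $\sigma$.

A pair $(\sigma,\tau)\in Y\times Y$ is {\bf regular} if $\gamma=\sigma^{-1}\tau$ is strongly regular.
We then call $g_\gamma$ the trace polynomial of the pair.
For $\sigma,\tau\in Y(\ZZ)$ we write $\Gamma_\sigma$ and $\Gamma_{\sigma,\tau}$ for the centralizers in $\Gamma$ of $\sigma$ and of the pair.
The proof of the first assertion below is the argument of \cite{st}, Theorem 2.1.2.

\begin{lemma}\label{reverser}
Let $\gamma\in G(\CC)$ be strongly regular and let $\sigma\in G(\CC)$, $\tau=\sigma\gamma$.
Then $\sigma\gamma\sigma^{-1}=\gamma^{-1}$ if and only if $\sigma,\tau\in Y$.
In that case $\sigma$ inverts the centralizer of $\gamma$, and no nonzero totally isotropic subspace is stable under both $\sigma$ and $\tau$.
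\end{lemma}
\pf We may assume $\gamma\in T$.
The element $J$ inverts $T$.
So if $\sigma$ inverts $\gamma$, both $\sigma$ and $\tau$ lie in $JT$, and every element of $JT$ inverts $T$ and has square $J^2=-1$.
Conversely, if $\sigma^2=\tau^2=-1$ then $\sigma\gamma\sigma^{-1}=\tau\sigma^{-1}=\tau^{-1}\sigma=\gamma^{-1}$.
A nonzero subspace stable under $\gamma$ contains some $e_i$ or $f_i$.
If it is also stable under $\sigma$, it contains both. \qed

\begin{lemma}\label{weight}
Let $\gamma\in\Gamma$ be real and strongly regular, and let $m$ be the rank of its centralizer in $\Gamma$.
Then $\sum|\Gamma_{\sigma,\tau}|^{-1}=2^m$, the sum being over the $\Gamma$-classes of pairs in $Y(\ZZ)^2$ with $\sigma^{-1}\tau$ conjugate to $\gamma$ in $\Gamma$.
\end{lemma}
\pf The centralizer $C$ is an arithmetic subgroup of a torus, hence a finitely generated abelian group.
The elements of $\Gamma$ inverting $\gamma$ form a coset $\sigma C$, and $c^{-1}\sigma c=\sigma c^2$ for $c\in C$.
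So there are $|C/C^2|$ classes of pairs, each with centralizer $C[2]=\{c\in C\mid c^2=1\}$.
Finally $|C/C^2|=2^m|C[2]|$. \qed

\subsection{Pairs over the Real Field}
Let $g\in\cP$ be separable, with real roots $t_1<\cdots<t_r$, and let $t_{r+1},\ldots,t_{r+s}$ be its roots in the upper half plane.
If $t_j\notin[-2,2]$, we write $t_j=\mu_j+\mu_j^{-1}$ with $|\mu_j|>1$.
For $\xi\in\{\pm1\}^r$ we put
$$p(\xi)=s+\#\{j\mid\xi_j>0\},\qquad p'(\xi)=s+\#\{j\mid\xi_jt_j>0\}.$$

\begin{lemma}\label{realpairs}
Suppose $g(\pm2)\neq0$.
If $g$ has a root in $(-2,2)$, no pair in $Y(\RR)^2$ has trace polynomial $g$.
Otherwise the $G(\RR)$-classes of such pairs $(\sigma,\tau)$ correspond bijectively to the vectors $\xi\in\{\pm1\}^r$, where $\xi_j$ is the sign of $S_\sigma$ on the $t_j$-eigenspace of $\gamma+\gamma^{-1}$.
We have $p(\sigma)=p(\xi)$ and $p(\tau)=p'(\xi)$, and the centralizer of the pair in $G(\RR)$ has order $2^{r+s}$.
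\end{lemma}
\pf The operator $\gamma+\gamma^{-1}$ is self-adjoint, commutes with $\sigma$ and $\tau$, and has minimal polynomial $g$.
So $\RR^{2n}$ is an orthogonal sum of subspaces $W_1,\ldots,W_{r+s}$, where $W_j$ is a plane over $K_j=\RR(t_j)$.
The form on $W_j$ is the real part of an alternating $K_j$-bilinear form, and $\sigma,\tau$ act on $W_j$ through $SL_2(K_j)$.
If $t_j\in(-2,2)$, then $\gamma$ acts on $W_j$ as a noncentral rotation, which is not conjugate to its inverse in $SL_2(\RR)$.
Otherwise $W_j$ has a symplectic basis in which
$$\gamma=\begin{pmatrix}\mu_j&0\\0&\mu_j^{-1}\end{pmatrix},\qquad
\sigma=\begin{pmatrix}0&-c^{-1}\\c&0\end{pmatrix},\qquad
\tau=\begin{pmatrix}0&-(c\mu_j)^{-1}\\c\mu_j&0\end{pmatrix}$$
with $c\in K_j^*$.
Every $c$ can occur, and a change of such a basis multiplies $c$ by an arbitrary square.
So we can take $c=\xi_j=\pm1$ for $j\le r$ and $c=1$ for $j>r$, and the basis is then unique up to sign.
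On a real plane $S_\sigma$ and $S_\tau$ are definite, with signs $\xi_j$ and $\xi_j\sgn t_j$.
On a complex plane both have signature $(2,2)$. \qed

\vskip2mm
Now fix $\sigma\in Y(\RR)$.
For each $r,s$ and each $\xi$ with $p(\xi)=p(\sigma)$, we fix planes $W_j$ and bases in which $\sigma$ has the above normal form, and we put
$$\tau_{\xi,g}=\sigma\cdot\textstyle\bigoplus_j\diag(\mu_j,\mu_j^{-1}).$$
These elements represent the $H_\sigma(\RR)$-classes of $\tau$ for which $(\sigma,\tau)$ has trace polynomial $g$.
For $X\ge1$ and $g$ in a bounded set we have, whenever the left side is defined,
\begin{equation}\label{limit}
X^{-1}\tau_{\xi,X\cdot g}=y_{\xi,g}+O(X^{-1}),\qquad y_{\xi,g}=\sigma\cdot\textstyle\bigoplus_j\diag(t_j,0).
\end{equation}
For any $y\in\g(\RR)$ the operator $P_y=-\sigma y-y\sigma$ commutes with $\sigma$ and is hermitian for $h_\sigma$.
Let $g_{\sigma,y}\in\cP$ be its characteristic polynomial as a complex linear map.
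This is invariant under conjugation of $y$ by $H_\sigma(\RR)$, and $g_{\sigma,Xy}=X\cdot g_{\sigma,y}$.
For $\tau\in Y(\RR)$ we have $P_\tau=\gamma+\gamma^{-1}$, so $g_{\sigma,\tau}$ is the trace polynomial of the pair.

Let $t_1,\ldots,t_n$ be all the roots of $g$ and write $t_I=\prod_{j\in I}t_j$.
We put
$$\Delta(g)=\disc(g)\,g(0)\prod_{I,I'}(t_I^2-t_{I'}^2),$$
where $(I,I')$ runs over the ordered pairs of disjoint nonempty subsets of $\{1,\ldots,n\}$ of equal size.
This is a nonzero polynomial in the coefficients of $g$.
Let $\cP^0\subset\cP$ be the set where it does not vanish.

\begin{lemma}\label{generic}
Let $\cK\subset\cP^0$ be compact and let $X$ be large.
\begin{enumerate}
\item If $\gamma\in\Gamma$ and $g_\gamma\in X\cdot\cK$, then $\gamma$ is strongly regular and its centralizer in $\Gamma$ has rank $r+s$.
\item Given $\sigma\in Y(\RR)$ and $C>0$, there is a compact set $\Omega\subset H_\sigma(\RR)$, independent of $X$, with the following property.
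If $\tau\in Y(\RR)$, $g_{\sigma,\tau}\in X\cdot\cK$, $h\in H_\sigma(\RR)$, and both $\tau$ and $h^{-1}\tau h$ have norm at most $CX$, then $h\in\Omega$.
\end{enumerate}
\end{lemma}
\pf In both cases the roots of the trace polynomial are distinct and satisfy $|t_j|\asymp X$, so that $\gamma$ is strongly regular and $\mu_j=t_j(1+O(X^{-2}))$.

(1) The centralizer of $\gamma$ in $G$ is a $\QQ$-torus of $\RR$-rank $r+s$.
The group of integral points of a torus has rank equal to the $\RR$-rank minus the $\QQ$-rank (\cite{pr}, Section 4.5).
Suppose the $\QQ$-rank is positive.
The Galois group acts on the character group $\ZZ^n$ by signed permutations, so it fixes a nonzero vector with entries in $\{0,\pm1\}$.
The value of this character at $\gamma$ is a rational unit.
Thus $\mu_I=\pm\mu_{I'}$ for disjoint sets $I,I'$, not both empty.
For large $X$ this forces $|I|=|I'|$ and $t_I^2/t_{I'}^2=1+O(X^{-2})$.
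But this ratio is unchanged by scaling and is bounded away from $1$ on $\cK$.

(2) The matrix $\gamma/X=\sigma^{-1}\tau/X$ is bounded.
Each of the $n$ numbers $\mu_j/X$ is a simple eigenvalue of it, at distance $\gg1$ from the other eigenvalues.
By Cauchy's formula the corresponding spectral projections $\pi_j$ of $\CC^{2n}$ are bounded.
Since $S_\sigma(v,\gamma w)=S_\tau(v,w)$, the operator $\gamma$ is self-adjoint for $S_\sigma$.
So $\pi_j(w)=S_\sigma(v_j,w)v_j$, where $v_j$ is a $\mu_j$-eigenvector with $S_\sigma(v_j,v_j)=1$.
Hence the $v_j$ are bounded.
They are unique up to sign, and $v_1,\ldots,v_n,\sigma v_1,\ldots,\sigma v_n$ is a symplectic basis of $\CC^{2n}$.
The same applies to $h^{-1}\tau h$.
Thus $h$ carries one bounded symplectic basis to another, and so it is bounded. \qed

\subsection{An Integration Formula}
For $\tau\in Y$ let $A$ be the symmetric matrix $(S_\tau(e_i,e_j))$.
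The matrix of $S_\tau$ is symmetric and symplectic.
So if $A$ is invertible, this matrix equals
\begin{equation}\label{chart}
\begin{pmatrix}A&AZ\\ZA&ZAZ+A^{-1}\end{pmatrix}
\end{equation}
for a unique symmetric $Z$, and $(A,Z)$ are coordinates on an open subset of $Y$.
The stabilizer of $V_n$ in $G(\CC)$ is transitive on this subset and preserves $\bigwedge_{i\le j}dA_{ij}\wedge dZ_{ij}$.
As $Y$ carries a $G$-invariant volume form, this form extends to such a form $\omega_Y$.
Let $\omega_G$ be the invariant volume form on $G$ which takes the value $\pm1$ on a basis of $\g(\ZZ)$.
On $H=H_\sigma$ we use the form $\omega_H=\omega_G/\omega_Y$, where $H\bs G$ is identified with $Y$ by $x\mapsto x^{-1}\sigma x$.
All measures on the real and $\ell$-adic points of $G$, $Y$ and $H$ are those given by these forms.
For a function $\phi$ on $\g(\RR)$ or on $Y(\RR)$ we put
$$O_\phi(y)=\int_{H(\RR)}\phi(h^{-1}yh)\,dh.$$

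\begin{proposition}\label{weyl}
Let $\sigma\in Y(\RR)$ and let $\phi\ge0$ be measurable on $Y(\RR)$. Then
$$\int_{Y(\RR)}\phi(\tau)\,d\tau=2^n\int_{\cP}2^{-r-s}\sum_{p(\xi)=p(\sigma)}O_\phi(\tau_{\xi,g})\,dg,$$
where the sum is empty if $g$ has a root in $[-2,2]$.
\end{proposition}
\pf The $\tau$ for which $(\sigma,\tau)$ is not regular lie on a proper subvariety.
By Lemma~\ref{realpairs} it suffices to prove that $\omega_Y=\pm2^n\omega_H\wedge dg$ off this subvariety, with $\omega_H$ transported to the $H$-orbits.
This can be checked over $\CC$, so we take $\sigma=J$.

The lattice $\g(\ZZ)$ has a basis consisting of the diagonal matrices $E_1,\ldots,E_n$ and the usual root vectors $E_\alpha$, with $E_{-\alpha}=\tr E_\alpha$.
The matrix of the form attached to $x^{-1}Jx$ is $\tr xx$.
So the differential of $x\mapsto x^{-1}Jx$ at $1$ has kernel $\mathrm{Lie}(H)$ spanned by the $E_\alpha-E_{-\alpha}$.
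It sends $E_i$ to $2\,\partial/\partial A_{ii}$, and it sends the $E_\alpha$ with $\alpha>0$ to the remaining coordinate vectors of (\ref{chart}).
Therefore $\omega_Y$ takes the value $\pm2^n$ on the images of $(E_i,E_\alpha)$, and $\omega_H$ takes the value $\pm2^{-n}$ on $(E_\alpha-E_{-\alpha})_{\alpha>0}$.

Consider the map $H\times T\to Y$, $(h,a)\mapsto(ah)^{-1}J(ah)=h^{-1}(Ja^2)h$.
Modulo $\mathrm{Lie}(H)$ we have $a(E_\alpha-E_{-\alpha})a^{-1}\equiv(\alpha(a)-\alpha(a)^{-1})E_\alpha$.
Hence the pull back of $\omega_Y$ is
$$\pm4^n\prod_{\alpha>0}(\alpha(a)-\alpha(a)^{-1})\ \omega_H\wedge\bigwedge_i\frac{da_i}{a_i}.$$
With $\mu_i=a_i^2$ and $t_i=\mu_i+\mu_i^{-1}$, the product equals $\prod_i(\mu_i-\mu_i^{-1})\prod_{i<j}(t_i-t_j)$.
Also $dt_i=2(\mu_i-\mu_i^{-1})\,da_i/a_i$ and $dg=\pm\prod_{i<j}(t_i-t_j)\bigwedge_idt_i$.
So the pull back is $\pm2^n\omega_H\wedge dg$. \qed

\begin{corollary}\label{volume}
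For $X\ge1$ the set $\{\tau\in Y(\RR)\mid\|\tau\|\le X\}$ has volume $O(X^d)$.
There is a Radon measure $m_\infty$ on $\g(\RR)$ such that
$$X^{-d}\int_{Y(\RR)}\phi(\tau/X)\,d\tau\longrightarrow\int\phi\,dm_\infty\qquad(X\to\infty)$$
for all $\phi\in C_c(\g(\RR))$.
For each $\sigma\in Y(\RR)$, the set of $y$ with $\Delta(g_{\sigma,y})=0$ is $m_\infty$-null.
\end{corollary}
\pf We apply the proposition to $J$, which has index $n$ and compact centralizer $K$ in $G(\RR)$.
Only polynomials with $n$ real roots contribute, and $\|\tau_{\xi,g}\|=\max|\mu_j|\ge\max|t_j|/2$.
This gives the first assertion.
By (\ref{limit}) the second holds when $m_\infty$ is the image of the measure $\frac1{n!}\prod_{i<j}|t_i-t_j|\,dk\,dt$ on $K\times\RR^n$ under
$$(k,t)\longmapsto k^{-1}y(t)k,\qquad y(t)=\begin{pmatrix}0&0\\\diag(t_1,\ldots,t_n)&0\end{pmatrix}.$$
The function $\Delta(g_{\sigma,y})$ pulls back to an analytic function on the connected manifold $K\times\RR^n$, so we need only check that it is not identically zero.
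The image of the above map is the union of the $K$-conjugates of the nilradical of a parabolic subalgebra.
By the Iwasawa decomposition it is stable under $G(\RR)$.
We may therefore assume that $\sigma e_j=\xi_jf_j$ with $\xi_j=\pm1$.
Then $g_{\sigma,y(t)}$ has the roots $\xi_jt_j$, which are arbitrary real numbers. \qed

\section{Integral Complex Structures}
In this section we compute the density of $Y(\ZZ)$ in $Y(\RR)$ and count integral points with an error term.

\subsection{The Mass Formula}
\begin{lemma}\label{local}
For every prime $\ell$, the volume of $Y(\ZZ_\ell)$ is the Euler factor at $\ell$ of $\prod_{j=1}^nL_j/\zeta(2j)$.
For odd $\ell$ the set $Y(\ZZ_\ell)$ is one $G(\ZZ_\ell)$-class.
The elements $\tau\in Y(\ZZ_2)$ with $\det h_\tau\equiv(-1)^{n-p}\pmod4$ make up the fraction $\frac12(1+(-1)^{p-[n/2]}\theta)$ of its volume.
\end{lemma}
\pf A unimodular hermitian lattice over $\ZZ_\ell\otimes\ZZ[i]$ has an orthonormal basis when $\ell$ is odd.
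When $\ell=2$, we can split off either a vector of unit length, or a pair of vectors $v,w$ of even lengths with $h(v,w)=1$.
So in all cases the lattice has a Gram matrix $A\in GL_n(\ZZ_\ell)$.
The point $(A,Z)$ of (\ref{chart}), with $Z$ integral, has this Gram matrix in the basis $e_1,\ldots,e_n$.
It follows that each nonempty fibre of the reduction map $Y(\ZZ_\ell)\to G(\FF_\ell)$ is conjugate to a residue class of $(A,Z)$ modulo $\ell$, and has volume $\ell^{-2d}$.

For odd $\ell$ the image is one class, with centralizer $GL_n(\FF_\ell)$ or $U_n(\FF_\ell)$ according as $\chi(\ell)$ is $1$ or $-1$.
This gives the volume $\prod_j(1-\ell^{-2j})/(1-\chi(\ell)^j\ell^{-j})$.

Let $\ell=2$.
An element of the image is $1+N$, where $N^2=0$ and $N$ has rank $n$.
The elements of $G(\FF_2)$ of this shape correspond to the pairs consisting of a Lagrangian subspace $\ker N$ and a nondegenerate symmetric form $\langle v,Nw\rangle$ on $\FF_2^{2n}/\ker N$.
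They form one class in which this form is not alternating and, for even $n$, one class in which it is.
Both lie in the image: take $Z=0$, and for $A$ the identity or a sum of hyperbolic planes.
There are $\prod_{j\le n}(2^j+1)$ Lagrangian subspaces.
There are $2^d\prod_{j\le n,\ j\text{ odd}}(1-2^{-j})$ invertible symmetric matrices of size $n$ over $\FF_2$, and the fraction $\theta$ of them are alternating \cite{m}.
So the volume is
$$\prod_{j\le n}(1+2^{-j})\prod_{j\le n,\ j\text{ odd}}(1-2^{-j})=\prod_{j\le n}(1-2^{-2j})\prod_{j\le n,\ j\text{ even}}(1-2^{-j})^{-1},$$
as claimed.
Since $\langle v,Nv\rangle\equiv h_\tau(v,v)\pmod2$, a residue class $(A,Z)$ is of the alternating kind exactly when $A$ has even diagonal.
In that case $\det A\equiv(-1)^{n/2}\pmod4$.
Otherwise $A^{-1}$ also has an odd diagonal entry, and adding $2$ to the corresponding entry of $A$ changes $\det A$ modulo $4$.
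So each of the two values of $\det A$ modulo $4$ occurs on half of the residue class.
The last assertion follows. \qed

\vskip2mm
The group $\Gamma$ has finitely many classes in $Y(\ZZ)$.
We put
$$D_p=\sum_\sigma\frac{\vol(\Gamma_\sigma\bs H_\sigma(\RR))}{\vol(\Gamma\bs G(\RR))},$$
where $\sigma$ runs over the classes of index $p$, and we write $D(\tau)=D_{p(\tau)}$.

\begin{proposition}\label{mass}
We have $\vol(\Gamma\bs G(\RR))=\prod_{j=1}^n\zeta(2j)$ and
$$D_p=\big(1+(-1)^{p-[n/2]}\theta\big)\prod_{j=1}^n\frac{L_j}{\zeta(2j)}.$$
\end{proposition}
\pf The Tamagawa number of $G$ is $1$ and that of a unitary group is $2$ \cite{w}.
For the unitary group no convergence factors are needed if products over primes are taken in increasing order, since the Euler product of $L(1,\chi)$ then converges to $L(1,\chi)$.
The first fact gives $\vol(\Gamma\bs G(\RR))=\prod_\ell\vol(G(\ZZ_\ell))^{-1}=\prod_j\zeta(2j)$.
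The second shows that the sum of the covolumes over the genus of the lattice $h_\sigma$ is $2\prod_\ell\vol(H_\sigma(\ZZ_\ell))^{-1}$.
Hence this genus contributes $2\prod_\ell\vol(C_\ell)$ to $D_p$, where $C_\ell$ is the $G(\ZZ_\ell)$-class of $\sigma$.

By Landherr's theorem (\cite{sc}, Chapter 10), a collection of local hermitian forms $h_v$ of rank $n$, almost all unimodular, comes from a global form if and only if the product of the Hilbert symbols $(-1,\det h_v)_v$ is $1$.
The symbol is $(-1)^{n-p}$ at the real place and is $1$ for a unimodular form at an odd prime.
So the genera of index $p$ correspond to the classes $C_2$ with determinant congruent to $(-1)^{n-p}$ modulo $4$.
Now apply Lemma~\ref{local}. \qed

\subsection{Counting with an Error Term}
We record the case we need of a theorem of Benoist and Oh (\cite{bo}, Theorem 1.9).
It applies because $G$ is simple and simply connected, and $H_\sigma$ is a connected symmetric subgroup without nontrivial rational characters.

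\begin{theorem}[Benoist, Oh]\label{bo}
Let $\sigma\in Y(\ZZ)$.
There is $\beta>0$ such that, for every $\psi\in C_c^\infty(\Gamma\bs G(\RR))$, there is a constant $c_\psi$ with the following property.
For all $x\in G(\RR)$, the mean of $h\mapsto\psi(hx)$ over $\Gamma_\sigma\bs H_\sigma(\RR)$ differs from the mean of $\psi$ over $\Gamma\bs G(\RR)$ by at most $c_\psi\|x^{-1}\sigma x\|^{-\beta}$.
\end{theorem}
\noindent By the Banach--Steinhaus theorem, for $\psi$ supported in a fixed compact set we may take for $c_\psi$ a constant multiple of some $C^k$ norm of $\psi$.
We may also assume $\beta<1$.

\begin{proposition}\label{body}
There is $\delta>0$ such that, for every compactly supported Lipschitz function $\phi$ on $\g(\RR)$, all $x\in G(\RR)$ and all $X\ge1$,
$$\sum_{\tau\in Y(\ZZ)}\phi(x^{-1}\tau x/X)=\int_{Y(\RR)}D(\tau)\phi(\tau/X)\,d\tau+O(\|x\|^{2d+4}X^{d-\delta}).$$
\end{proposition}
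\pf For $0<\eta\le1$, let $\psi\ge0$ be a smooth function on $G(\RR)$ of integral $1$, supported within distance $\eta$ of the identity, with $C^k$ norm $O(\eta^{-m})$ for a fixed $m$.
Let $\Phi$ be a bounded measurable function on $Y(\RR)$, supported where $\|\tau\|\le R$.
We apply Theorem~\ref{bo} to the sum of $\psi$ over $\Gamma$, for each $\Gamma$-class in $Y(\ZZ)$.
Unfolding gives
\begin{eqnarray*}
\int_{G(\RR)}\psi(z)\sum_{\tau\in Y(\ZZ)}\Phi(z^{-1}\tau z)\,dz
&=&\int_{Y(\RR)}\Phi(\tau)\big(D(\tau)+O(\eta^{-m}\|\tau\|^{-\beta})\big)\,d\tau\\
&=&\int_{Y(\RR)}D(\tau)\Phi(\tau)\,d\tau+O(\|\Phi\|_\infty\eta^{-m}R^{d-\beta}),
\end{eqnarray*}
where we used Corollary~\ref{volume} and the inequality $\|\tau\|\ge1$.
Taking $\eta=1$ and for $\Phi$ the indicator function of a ball, we see that $Y(\ZZ)$ has $O(R^d)$ points of norm at most $R$.

Now take $\Phi(\tau)=\phi(x^{-1}\tau x/X)$, so that $R\ll X\|x\|^2$.
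For $z$ in the support of $\psi$, the difference $\Phi(z^{-1}\tau z)-\Phi(\tau)$ is $O(\eta\|x\|^4)$ and vanishes unless $\|\tau\|\ll R$.
So the left side above is $\sum_\tau\Phi(\tau)+O(\eta\|x\|^4R^d)$.
The main term does not depend on $x$, and the result follows with $\eta=X^{-\delta}$, $\delta=\beta/(m+1)$. \qed

\section{Estimates in the Cusp}
Proposition~\ref{body} is useful only while $\|x\|$ is below a small power of $X$.
In this section we prove an upper bound which covers the remaining range.
For $a\in T(\RR)$ with positive entries and $\nu\in\ZZ^n$ we write $a^\nu=\prod a_i^{\nu_i}$.
The half sum of the positive roots is $\rho=(n,n-1,\ldots,1)$.

\subsection{The Open Orbit}
For $\tau\in Y$ and $k\le n$, let $M_k(\tau)$ be the determinant of $(S_\tau(e_i,e_j))_{i,j\le k}$.
Let $Y^0$ be the open subset of $Y$ where $M_1\cdots M_n\neq0$.
For $M=(M_1,\ldots,M_n)$ with nonzero entries, let $\tau_M$ be the point with coordinates $Z=0$ and $A=\diag(y_1,\ldots,y_n)$, where $y_k=M_k/M_{k-1}$ and $M_0=1$.
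By (\ref{chart}) and the Gram--Schmidt process, each $\tau\in Y^0$ is $u^{-1}\tau_Mu$ for a unique $M$ and a unique $u\in U$, over any field containing its coordinates.
Writing $A=\tr v\,\diag(y_1,\ldots,y_n)\,v$ with $v$ upper unitriangular, we have
$$dA=\pm\prod_ky_k^{n-k}\,dy\,dv=\pm\,dM\,dv.$$
So in these coordinates
\begin{equation}\label{dudm}
d\tau=du\,dM,
\end{equation}
where the Haar measure $du=dv\,dZ$ gives volume $1$ to $U(\ZZ_\ell)$ and to $U(\ZZ)\bs U(\RR)$.

For $M\in(\ZZ\setminus\{0\})^n$, let $N(M)$ be the number of $U(\ZZ)$-classes of points of $Y(\ZZ)$ with minors $M$.

\begin{lemma}\label{dirichlet}
For every $\ve>0$, the series $\sum_MN(M)|M_1\cdots M_n|^{-1-\ve}$ converges.
\end{lemma}
\pf The set $U(\QQ)/U(\ZZ)$ is the restricted product of the sets $U(\QQ_\ell)/U(\ZZ_\ell)$.
So $N(M)=\prod_\ell N_\ell(M)$, where
$$N_\ell(M)=\vol\{u\in U(\QQ_\ell)\mid u^{-1}\tau_Mu\in Y(\ZZ_\ell)\}.$$
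If all $M_k$ are $\ell$-adic units, then $u^{-1}\tau_Mu$ is integral exactly when $v$ and $Z$ are, so $N_\ell(M)=1$.
For $j\in\ZZ_{\ge0}^n$, let $N_\ell^*(j)$ be the supremum of $N_\ell(M)$ over the $M\in\ZZ_\ell^n$ with valuations $j$.
Let $Y_j$ be the set of points of $Y(\ZZ_\ell)$ whose minors have these valuations, and put $|j|=\sum j_k$.
Conjugation by $T(\ZZ_\ell)$ shows that $N_\ell(M)$ does not change when the $M_k$ are multiplied by squares of units.
These squares have measure at least $1/8$ in $\ZZ_\ell$.
Hence (\ref{dudm}) gives $8^{-n}\ell^{-|j|}N_\ell^*(j)\le\vol(Y_j)$.
By (\ref{dudm}) and Lemma~\ref{local},
$$\sum_{j\neq0}\vol(Y_j)=\vol(Y(\ZZ_\ell))-(1-\ell^{-1})^n=O(\ell^{-1}).$$
So the series is at most
$$2^n\prod_\ell\sum_jN_\ell^*(j)\ell^{-(1+\ve)|j|}\le2^n\prod_\ell\big(1+O(\ell^{-1-\ve})\big)<\infty.\eqno\qed$$

\begin{proposition}\label{open}
Let $b\in T(\RR)$ have positive entries and let $X\ge1$, $\ve>0$.
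The number of $\tau\in Y(\ZZ)\cap Y^0$ with $\|b^{-1}\tau b\|\le X$ is
$$\ll X^d(X\|b\|)^\ve\prod_{\alpha>0}\max(1,\alpha(b)^{-1}).$$
\end{proposition}
\pf Let $U_b$ be the set of elements $\exp(\sum_{\alpha>0}x_\alpha E_\alpha)$ with $|x_\alpha|\le c\min(1,\alpha(b))$.
Here $c>0$ depends only on $n$ and is so small that $U_b$ injects into $U(\ZZ)\bs U(\RR)$.
The volume of $U_b$ is $\asymp\prod_{\alpha>0}\min(1,\alpha(b))$, and $b^{-1}U_bb$ is bounded independently of $b$.
So, for a constant $C$, each $\tau$ to be counted satisfies $\|(ub)^{-1}\tau(ub)\|\le CX$ for all $u\in U_b$.
Therefore the required number, multiplied by $\vol(U_b)$, is at most
$$\int_{U(\ZZ)\bs U(\RR)}\#\{\tau\in Y(\ZZ)\cap Y^0\mid\|(ub)^{-1}\tau(ub)\|\le CX\}\,du=\sum_MN(M)N_\infty(M,CX),$$
where $N_\infty(M,R)=\vol\{u\in U(\RR)\mid\|(ub)^{-1}\tau_M(ub)\|\le R\}$.

If $1\le M_k'/M_k\le2$ for all $k$, then $\tau_{M'}$ is the conjugate of $\tau_M$ by a bounded element of $T(\RR)$, which commutes with $b$.
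Hence $N_\infty(M,CX)\ll N_\infty(M',C'X)$ for a constant $C'$.
We integrate over these $M'$ and use (\ref{dudm}) and Corollary~\ref{volume} to get
$$|M_1\cdots M_n|\,N_\infty(M,CX)\ll\vol\{\tau\in Y(\RR)\mid\|b^{-1}\tau b\|\le C'X\}\ll X^d.$$
Moreover $N_\infty(M,CX)=0$ unless $|M_k|\ll(X\|b\|^2)^k$ for all $k$.
By Lemma~\ref{dirichlet}, applied with a smaller $\ve$, the sum is $\ll X^d(X\|b\|)^\ve$. \qed

\subsection{Moving into the Open Orbit}
Let $w\in\Gamma$ be a monomial matrix.
We define $\nu=\nu(w)\in\ZZ^n$ by $(w^{-1}aw)^\rho=a^\nu$.
Thus $\nu_i=n+1-k$ if $we_k=\pm e_i$, and $\nu_i=-(n+1-k)$ if $we_k=\pm f_i$.

\begin{lemma}\label{move}
There is a finite set $\Xi\subset U(\ZZ)$ with the following property.
For every $\tau\in Y(\QQ)$ there are $u\in\Xi$ and a monomial matrix $w\in\Gamma$ such that $(uw)^{-1}\tau(uw)\in Y^0$ and $\nu=\nu(w)$ satisfies
\begin{equation}\label{partial}
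\nu_1+\cdots+\nu_k\ge\frac{k+1}2\qquad\text{for all $k\le n$ with $\tau V_k\neq V_k$.}
\end{equation}
\end{lemma}
\pf We first show that $\tau$ is conjugate under $U(\QQ)$ to a monomial matrix, by a standard argument (cf. \cite{sp}).
Conjugation by $\tau$ is an automorphism $\iota$ of $G$ of order $2$, which preserves $B\cap\iota(B)$.
By the Bruhat decomposition this intersection is $T'\ltimes U'$, with $T'$ a split maximal torus of $G$ and $U'$ unipotent.
The group $U'(\QQ)$ permutes the split maximal tori of $T'U'$ simply transitively.
If $\iota(T')=vT'v^{-1}$ with $v\in U'(\QQ)$, then $\iota(v)v=1$.
Square roots in $U'(\QQ)$ exist and are unique, so $\iota(v^{1/2})=v^{-1/2}$, and $\iota$ preserves $v^{1/2}T'v^{-1/2}$.
This torus is $u_1Tu_1^{-1}$ for some $u_1\in U(\QQ)$, and $\tau_1=u_1^{-1}\tau u_1$ is monomial.

Since $\tau_1$ has no rational eigenvalue, it permutes the $2n$ coordinate lines by an involution without fixed points.
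So $\{1,\ldots,n\}$ is partitioned into blocks of three kinds.
To each block we attach a list of vectors:
\begin{center}
\begin{tabular}{clll}
kind&block&condition&list\\\hline
(a)&$\{i\}$&$\tau_1e_i\in\QQ f_i$&$e_i$\\
(b)&$\{i<j\}$&$\tau_1e_i\in\QQ f_j,\ \tau_1e_j\in\QQ f_i$&$e_j,\ e_i$\\
(c)&$\{i<j\}$&$\tau_1e_i\in\QQ e_j,\ \tau_1f_j\in\QQ f_i$&$f_j,\ e_i$
\end{tabular}
\end{center}
We concatenate these lists, taking first the blocks of kinds (a) and (b) in any order, and then those of kind (c) in decreasing order of $j$.
Each index occurs once, so the result is $we_1,\ldots,we_n$ for a monomial matrix $w\in\Gamma$.

Let us prove (\ref{partial}).
Suppose that $\tau V_k\neq V_k$, so that $\tau_1V_k\neq V_k$.
Let $m$ be the number of blocks of kind (c) contained in $\{1,\ldots,k\}$.
Then $l=k-2m\ge1$.
These $m$ blocks come last in our order.
So they receive the values $(\nu_i,\nu_j)=(1,-2),(3,-4),\ldots,(2m-1,-2m)$, with total $-m$.
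The coordinate $\nu_j$ is negative only when $j$ is the larger index of a block of kind (c).
Hence each of the other $l$ indices $i\le k$ has $\nu_i\ge2m+1$, and
$$\nu_1+\cdots+\nu_k\ge l(2m+1)-m\ge m+l\ge\frac{k+1}2.$$

Next, let $u_2\in U(\QQ)$ act by $e_j\mapsto e_j+e_i$, $f_i\mapsto f_i-f_j$ on each block of kind (b) and by $f_j\mapsto f_j+e_i$, $f_i\mapsto f_i+e_j$ on each block of kind (c), fixing the other basis vectors.
Distinct blocks are orthogonal for $S_{\tau_1}$.
A list of kind (a) is a non-isotropic vector.
A list $v,e_i$ of kind (b) or (c) consists of two isotropic vectors with $S_{\tau_1}(v,e_i)\neq0$, and $u_2$ turns it into $v+e_i,e_i$.
So $S_{\tau_1}$ is nondegenerate on $u_2wV_k$ for every $k$.
In other words, the function
$$u\longmapsto\prod_kM_k\big((uw)^{-1}\tau(uw)\big)$$
on $U$ does not vanish at $u_1u_2$.
In the coordinates $u=\prod_{\alpha>0}(1+x_\alpha E_\alpha)$ it is a polynomial of degree at most a constant $C$ depending only on $n$.
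Hence it is nonzero at a point with all $x_\alpha\in\{0,1,\ldots,C\}$.
We let $\Xi$ be the set of these points. \qed

\begin{theorem}\label{cusp}
Let $a\in T(\RR)$ with $a_1\ge\cdots\ge a_n\ge1$ and put $a_{n+1}=1$.
Let $X\ge1$ and $\ve>0$.
The number of $\tau\in Y(\ZZ)$ such that $\|a^{-1}\tau a\|\le X$, and $\tau V_k\neq V_k$ whenever $a_k>a_{k+1}$, is
$$\ll X^d(Xa_1)^\ve\,a^\rho\,(a_1a_2\cdots a_n)^{-1/2}\,a_1^{-1/2}.$$
\end{theorem}
\pf There are boundedly many pairs $(u,w)$ in Lemma~\ref{move}.
We fix one which occurs for some $\tau$ as in the statement, and count the $\tau$ for which it occurs.
Put $\tau'=(uw)^{-1}\tau(uw)$ and $b=w^{-1}aw$.
As $a^{-1}ua$ is bounded, we have $\tau'\in Y(\ZZ)\cap Y^0$ and $\|b^{-1}\tau'b\|\ll X$.
Since $w$ permutes the roots, $\prod_{\alpha>0}\max(\alpha(b),\alpha(b)^{-1})=a^{2\rho}$.
Therefore
$$\prod_{\alpha>0}\max(1,\alpha(b)^{-1})=a^\rho b^{-\rho}=a^{\rho-\nu},$$
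and Proposition~\ref{open} gives the bound $X^d(Xa_1)^\ve a^{\rho-\nu}$.
By (\ref{partial}),
$$a^\nu=\prod_{k=1}^n\Big(\frac{a_k}{a_{k+1}}\Big)^{\nu_1+\cdots+\nu_k}\ge\prod_{k=1}^n\Big(\frac{a_k}{a_{k+1}}\Big)^{(k+1)/2}=(a_1\cdots a_n)^{1/2}a_1^{1/2}.\eqno\qed$$

\subsection{Averaging over the Unitary Group}
\begin{proposition}\label{average}
Let $\sigma\in Y(\ZZ)$ and $H=H_\sigma$.
Let $\cE\subset\Gamma_\sigma\bs H(\RR)$ be measurable and let $\phi\in C_c(\g(\RR))$, $\phi\ge0$.
Then, as $X\to\infty$,
$$\int_\cE\sum_\tau\phi(h^{-1}\tau h/X)\,dh\le\vol(\cE)\int_{Y(\RR)}D(\tau)\phi(\tau/X)\,d\tau+o(X^d),$$
where the sum is over the $\tau\in Y(\ZZ)$ with $(\sigma,\tau)$ regular.
Equality holds if $g_{\sigma,y}\in\cP^0$ for all $y$ in the support of $\phi$.
\end{proposition}
\pf We can approximate $\phi$ uniformly from above and below by nonnegative Lipschitz functions supported near the support of $\phi$.
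By Corollary~\ref{volume} we may therefore assume that $\phi$ is Lipschitz.
Fix $\eta>0$ with $(2d+4)\eta<\delta$.
Consider first the part of $\cE$ represented by elements with $\|h\|\le X^\eta$.
Its volume tends to $\vol(\cE)$.
By Proposition~\ref{body}, if we summed over all $\tau\in Y(\ZZ)$, this part would contribute the right side of the inequality.
Under the last hypothesis, only regular pairs contribute to that sum for large $X$, by Lemma~\ref{generic}.
It remains to show that the rest of $\Gamma_\sigma\bs H(\RR)$ contributes $o(X^d)$.

Let $q$ be the Witt index of $h_\sigma$ over $\QQ(i)$.
If $q=0$ the quotient is compact and we are done.
Otherwise a Witt decomposition gives $x_0\in G(\QQ)$ such that $x_0^{-1}\sigma x_0$ preserves the spans of $e_{2i-1},e_{2i}$ and of $f_{2i-1},f_{2i}$ for all $i\le q$.
The elements $a\in T$ with
$$(a_1,\ldots,a_n)=(b_1,b_1,\ldots,b_q,b_q,1,\ldots,1)$$
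form a maximal $\QQ$-split torus of $x_0^{-1}Hx_0$.
Its positive roots are $b_ib_j^{\pm1}$ $(i<j)$, $b_i$ and $b_i^2$, with multiplicities $2$, $2(n-2q)$ and $1$.
Their product is $\prod_ib_i^{2n-4i+2}$.
By reduction theory (\cite{b}, Sections 12, 13 and 15), the quotient is covered by finitely many $H(\QQ)$-translates of a Siegel set.
Hence there are a finite set $C\subset H(\QQ)$ and a compact set $\Omega\subset H(\RR)$ such that, for $\Psi\ge0$,
$$\int_{\Gamma_\sigma\bs H(\RR)}\Psi\ll\sum_{c\in C}\int_{b_1\ge\cdots\ge b_q\ge1}\ \sup_{z\in\Omega}\Psi(cx_0ax_0^{-1}z)\prod_{i=1}^qb_i^{-(2n-4i+2)}\frac{db_i}{b_i}.$$
As $G(\QQ)=\Gamma B(\QQ)$, we can write $cx_0=\gamma_cx_c$ with $\gamma_c\in\Gamma$ and $x_c\in B(\QQ)$.
Then $\gamma_c^{-1}\sigma\gamma_c$ preserves $V_2,V_4,\ldots,V_{2q}$.
Also $a^{-1}x_ca$ is bounded, so $h=cx_0ax_0^{-1}z$ is the product of $\gamma_ca$ and a bounded element.
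If $\tau$ contributes to the sum at $h$, then $\tau'=\gamma_c^{-1}\tau\gamma_c\in Y(\ZZ)$ satisfies $\|a^{-1}\tau'a\|\ll X$.
By Lemma~\ref{reverser}, $\tau'$ preserves none of $V_2,V_4,\ldots,V_{2q}$.
Since $a^\rho=\prod_ib_i^{2n-4i+3}$, Theorem~\ref{cusp} shows that the sum at $h$ is
$$\ll X^{d+\ve}\,b_1^{\ve-1/2}\prod_{i=1}^qb_i^{2n-4i+2}.$$
On the part of the quotient under consideration we have $b_1\gg X^\eta$.
So its contribution is
$$\ll X^{d+\ve}\int_{b_1\gg X^\eta}b_1^{\ve-1/2}(\log b_1)^{q-1}\frac{db_1}{b_1},$$
which is $o(X^d)$ when $\ve$ is small in terms of $\eta$. \qed

\section{Real Classes in $Sp_{2n}(\ZZ)$}
In this section we prove the counting and equidistribution theorems.

\subsection{The Asymptotic Formula}
For $g\in\cP$ we put
$$\kappa(g)=\begin{cases}1+\theta^2\sgn g(0)&\text{if $g$ has a real root,}\\(1+\theta)^2&\text{otherwise.}\end{cases}$$
Thus $\kappa=1$ for odd $n$.
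For a function $F\ge0$ on $\cP$ we put
$$W_X(F)=\sum_{(\sigma,\tau)}\frac{F(X^{-1}\cdot g_{\sigma,\tau})}{|\Gamma_{\sigma,\tau}|},$$
the sum being over the $\Gamma$-classes of regular pairs in $Y(\ZZ)^2$.

\begin{proposition}\label{pairs}
\begin{enumerate}
\item If $F\in C_c(\cP^0)$ and $F\ge0$, then
$$X^{-d}W_X(F)\longrightarrow c_n\int_\cP2^{r+s}\kappa(g)F(g)\,dg.$$
\item Let $\cB\subset\cP$ be bounded and let $\ve>0$.
There is a compact set $\cK\subset\cP^0$ such that $W_X(1_{\cB\setminus\cK})\le\ve X^d$ for all large $X$.
\end{enumerate}
\end{proposition}
\pf Let $\sigma$ run over representatives of the $\Gamma$-classes in $Y(\ZZ)$.
For $\phi\ge0$, unfolding gives
\begin{equation}\label{unfold}
\int_{\Gamma_\sigma\bs H_\sigma(\RR)}\sum_\tau\phi(h^{-1}\tau h/X)\,dh=\sum_{\tau\bmod\Gamma_\sigma}\frac{O_\phi(\tau/X)}{|\Gamma_{\sigma,\tau}|},
\end{equation}
where on both sides $\tau\in Y(\ZZ)$ and $(\sigma,\tau)$ is regular.

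(1) By a partition of unity we may assume that $F$ is supported in the interior of a small closed ball $\cK\subset\cP^0$, on which the roots are numbered continuously.
Fix $\sigma$.
Choose $\phi_0\in C_c(\g(\RR))$, $\phi_0\ge0$, which is positive at all the points $y_{\xi,g}$ with $g\in\cK$ and $p(\xi)=p(\sigma)$.
By Lemma~\ref{generic}(2), the integral $O_{\phi_0}(X^{-1}\tau_{\xi,X\cdot g})$ may be taken over a fixed compact neighbourhood of $1$ in $H_\sigma(\RR)$.
By (\ref{limit}) it then converges, uniformly on $\cK$, to a positive continuous function $o_\xi(g)$.

If $g_{\sigma,y}\in\cK$, let $\xi(y)$ be the vector of signs of $S_\sigma$ on the eigenspaces of $P_y$ for the real eigenvalues.
It is locally constant and $H_\sigma(\RR)$-invariant, and $p(\xi(y))=p(\sigma)$.
We put
$$\phi(y)=\phi_0(y)F(g_{\sigma,y})/o_{\xi(y)}(g_{\sigma,y})$$
for these $y$, and $\phi(y)=0$ elsewhere.
Then $\phi\in C_c(\g(\RR))$ and $O_\phi(\tau/X)=(1+o(1))F(X^{-1}\cdot g_{\sigma,\tau})$, uniformly in $\tau\in Y(\RR)$.
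By (\ref{unfold}) and Propositions~\ref{average} and \ref{weyl}, the contribution of $\sigma$ to $X^{-d}W_X(F)$ tends to
$$\vol(\Gamma_\sigma\bs H_\sigma(\RR))\int_\cP2^{n-r-s}\sum_{p(\xi)=p(\sigma)}D_{p'(\xi)}\,F(g)\,dg.$$
Summing over $\sigma$, we obtain the limit
$$\vol(\Gamma\bs G(\RR))\int_\cP2^{s}\sum_{\xi\in\{\pm1\}^r}D_{p(\xi)}D_{p'(\xi)}\,F(g)\,dg.$$
By Proposition~\ref{mass}, it remains to check that the mean over $\xi$ of
$$\big(1+(-1)^{p(\xi)-[n/2]}\theta\big)\big(1+(-1)^{p'(\xi)-[n/2]}\theta\big)$$
is $\kappa(g)$.
We may assume that $n$ is even.
If $r=0$, then $p(\xi)=p'(\xi)=n/2$.
If $r>0$, the two terms linear in $\theta$ have mean zero, and $(-1)^{p(\xi)+p'(\xi)}=\prod_{j\le r}\sgn t_j=\sgn g(0)$.

(2) Let $F_1\ge F_2\ge\cdots$ be functions in $C_c(\cP)$ which decrease to the indicator function of the compact set $\overline\cB\setminus\cP^0$, each being equal to $1$ on a neighbourhood of this set.
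By (\ref{limit}), the elements $X^{-1}\tau_{\xi,X\cdot g}$ with $g$ in the support of $F_1$ are bounded.
So there is $\phi_0\in C_c(\g(\RR))$, $\phi_0\ge0$, with $O_{\phi_0}\ge1$ at all of them.
We use (\ref{unfold}) and Proposition~\ref{average} with $\phi(y)=\phi_0(y)F_k(g_{\sigma,y})$.
By Corollary~\ref{volume},
$$\limsup_{X\to\infty}X^{-d}W_X(F_k)\ll\sum_\sigma\int\phi_0(y)F_k(g_{\sigma,y})\,dm_\infty(y),$$
with a constant independent of $k$, and the right side tends to $0$ as $k\to\infty$.
For a large $k$, we take for $\cK$ the closure of the set of $g\in\cB$ with $F_k(g)<1$. \qed

\begin{theorem}\label{main}
Let $n\ge1$ and let $\cB\subset\cP$ be a bounded set whose boundary has measure zero.
As $X\to\infty$, the number of real strongly regular conjugacy classes of $Sp_{2n}(\ZZ)$ with trace polynomial in $X\cdot\cB$ is
$$\Big(\prod_{j=1}^n\frac{L_j^2}{\zeta(2j)}\int_\cB\kappa(g)\,dg+o(1)\Big)X^{n(n+1)/2}.$$
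\end{theorem}
\pf By Lemmas~\ref{reverser} and \ref{weight}, the sum $W_X$ counts exactly the real strongly regular classes, each with a weight $2^m\ge1$.
By Proposition~\ref{pairs}(2), the classes with $X^{-1}\cdot g_\gamma\in\cB\setminus\cK$ therefore number at most $\ve X^d$, for a suitable compact set $\cK\subset\cP^0$.
On a compact subset of $\cP^0$ the weight is $2^{r+s}$ for large $X$, by Lemma~\ref{generic}(1), and $r+s$ is locally constant on $\cP^0$.
Applying Proposition~\ref{pairs}(1) to $2^{-r-s}F$, we get
$$X^{-d}\sum_\gamma F(X^{-1}\cdot g_\gamma)\longrightarrow c_n\int_\cP\kappa(g)F(g)\,dg$$
for all nonnegative $F\in C_c(\cP^0)$, the sum being over the real strongly regular classes.
The boundary of $\cB$ and the set $\cP\setminus\cP^0$ have measure zero.
So the theorem follows on approximating the indicator function of $\cB$ from above and below. \qed

\begin{corollary}\label{bytrace}
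The number of real conjugacy classes of $Sp_{2n}(\ZZ)$ with distinct positive eigenvalues and trace at most $X$ is asymptotic to
$$c_n(1+\theta^2)\,\frac{1!\,2!\cdots(n-1)!}{2^{n(n-1)/2}\,d!}\,X^d.$$
For $n=1$ this is $\frac38X$, and for $n=2$ it is $\frac{85}{1024}X^3$.
\end{corollary}
\pf Let $\cB^+$ be the set of polynomials with positive roots of sum at most $1$.
On this set $\kappa=1+\theta^2$.
By homogeneity,
$$n!\,d!\,\vol(\cB^+)=\int_{t_j>0}e^{-\sum t_j}\prod_{i<j}|t_i-t_j|\,dt.$$
By the Laguerre form of Selberg's integral (see \cite{fw}) and the duplication formula, the right side is $\prod_{j=0}^{n-1}2^{-j}(j+1)!$.
Now apply the theorem to $\cB^+$. \qed

\vskip2mm
\noindent{\bf Remarks :}

{\bf 1.} The set $X\cdot\cB$ contains $(\vol(\cB)+o(1))X^d$ integral polynomials, so $c_n\kappa$ is the mean number of real classes per polynomial.
Nevertheless almost all polynomials carry no real class.
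Indeed $\gamma-\gamma^{-1}$ anticommutes with $\sigma$, so it is an antilinear map of a free $\ZZ[i]$-module, say with matrix $Q$.
Its square is $(\gamma+\gamma^{-1})^2-4$.
Hence $g_\gamma(2)g_\gamma(-2)=|\det Q|^2$ is a sum of two squares, which is a condition of density zero.

{\bf 2.} Some regularity hypothesis is needed for $n\ge2$.
The matrices $\left(\begin{smallmatrix}1&Z\\0&1\end{smallmatrix}\right)$ with $Z=\diag(m,-m)$, $m\ge1$, give infinitely many real classes of $Sp_4(\ZZ)$ with the same trace polynomial.
We do not estimate here the number of real semisimple classes with a repeated eigenvalue.

\subsection{Reciprocal Geodesics}
For $\xi\in\{\pm1\}^n$ let $J_\xi\in Y(\ZZ)$ be given by $J_\xi e_j=\xi_jf_j$.
By a {\bf reciprocal orbit} we mean a triple $(\Gamma x,\lambda,\xi)$, where $x\in G(\RR)$ and
$$\lambda=\diag(\lambda_1,\ldots,\lambda_n,-\lambda_1,\ldots,-\lambda_n),\qquad\lambda_1>\cdots>\lambda_n>0,$$
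such that $\gamma=xe^\lambda x^{-1}$ and $\sigma=xJ_\xi x^{-1}$ both lie in $\Gamma$.
The curve $t\mapsto\Gamma xe^{t\lambda}$, $0\le t\le1$, is closed, and
\begin{equation}\label{retrace}
\Gamma xe^{(1-t)\lambda}=\Gamma xe^{t\lambda}J_\xi.
\end{equation}
So it projects to a closed geodesic on the Siegel modular variety which coincides with its own reverse.
Let $\cR_X$ be the set of reciprocal orbits for which $\gamma$ has trace at most $X$.
By Lemma~\ref{realpairs}, each class of regular pairs $(\sigma,\tau)$ for which $\gamma$ has positive eigenvalues gives $2^n/|\Gamma_{\sigma,\tau}|$ reciprocal orbits.
Hence $|\cR_X|=2^nW_X(1_{\cB^+})\asymp X^d$.

\begin{theorem}\label{equi}
Let $\psi\in C_c(\Gamma\bs G(\RR))$ have mean $\bar\psi$ for the invariant probability measure.
Then
$$\frac1{|\cR_X|}\sum_{(\Gamma x,\lambda,\xi)\in\cR_X}\Big|\int_0^1\psi(\Gamma xe^{t\lambda})\,dt-\bar\psi\Big|\longrightarrow0\qquad(X\to\infty).$$
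\end{theorem}
\pf For $z\in\Gamma\bs G(\RR)$ put $I(z,\lambda)=\int_0^{1/2}(\psi(ze^{t\lambda})-\bar\psi)\,dt$.
Fix $\eta>0$, and call a member of $\cR_X$ bad if $|I(\Gamma x,\lambda)|>\eta$.
By (\ref{retrace}), the integral of $\psi$ over the second half of an orbit is the integral over the first half of one of finitely many translates of $\psi$.
So it suffices to show, for all $\psi$ and $\eta$, that there are $o(X^d)$ bad orbits.

Let $\ve>0$ and put $\Lambda=\diag(1,\ldots,1,-1,\ldots,-1)\in\g$.
We claim that, after discarding at most $\ve X^d$ orbits, we may assume that
\begin{equation}\label{tight}
\lambda_0=\lambda-(\log X)\Lambda,\quad\Gamma x\quad\text{and}\quad\Gamma xe^{\lambda/2}\quad\text{lie in fixed compact sets.}
\end{equation}
For $\lambda_0$ this follows from Proposition~\ref{pairs}(2).
For $\Gamma x$, we may assume that $\sigma$ is one of our finitely many representatives.
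Then $x=hx_{\sigma,\xi}$, with $x_{\sigma,\xi}$ fixed and $h\in H_\sigma(\RR)$, and $\tau=\sigma\gamma$ satisfies $\|h^{-1}\tau h\|\ll X$.
Take $\phi\ge0$ equal to $1$ on a large ball, and let $\cE$ be the complement of a compact subset of $\Gamma_\sigma\bs H_\sigma(\RR)$.
If $\Gamma_\sigma h$ lies outside a slightly larger compact set, the class of $\tau$ contributes $\gg1$ to the integral in Proposition~\ref{average}.
So the number of such orbits is $\ll(\vol(\cE)+o(1))X^d$, and $\vol(\cE)$ can be made as small as we please.
The same then holds for $\Gamma xe^{\lambda/2}$, because $(\Gamma x,\lambda,\xi)\mapsto(\Gamma xe^{\lambda/2},\lambda,\xi)$ is a bijection of $\cR_X$; it replaces $\sigma$ by $\gamma\sigma$.
This proves the claim.

Let $\cE_X$ be the set of $z\in\Gamma\bs G(\RR)$ such that $|I(z,(\log X)\Lambda+\lambda_0)|>\eta/2$ for some $\lambda_0$ in our compact set.
For fixed $\lambda_0$, the $L^2$ norm of $z\mapsto I(z,(\log X)\Lambda+\lambda_0)$ tends to $0$, because the matrix coefficients of $\psi-\bar\psi$ vanish at infinity \cite{hm}.
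Since $\psi$ is uniformly continuous, these functions depend continuously on $\lambda_0$, uniformly in $z$ and $X$.
It follows that $\vol(\cE_X)\to0$.

Let $\Omega_X$ be the set of elements $\exp(y)$, where $y\in\g(\RR)$ has norm at most $c$ and its lower left block of size $n$ has norm at most $c/X$.
Then $\vol(\Omega_X)\asymp X^{-d}$, and $e^{-t\lambda}ue^{t\lambda}=1+O(c)$ for $u\in\Omega_X$ and $0\le t\le1/2$.
If $c$ is small enough, we therefore have $\Gamma x\Omega_X\subset\cE_X$ for every bad orbit satisfying (\ref{tight}).

These sets overlap boundedly.
To see this, fix $z\in G(\RR)$ and suppose that $z=xu$, where $u\in\Omega_X$ and $(\Gamma x,\lambda,\xi)$ satisfies (\ref{tight}).
Put $a=\exp(\frac12(\log X)\Lambda)$ and $u'=a^{-1}ua$.
Then $\Gamma z$ and $\Gamma za$ lie in a fixed compact set, while
$$z^{-1}\sigma z=u^{-1}J_\xi u\qquad\text{and}\qquad(za)^{-1}\gamma\sigma(za)=u'^{-1}e^{\lambda_0}J_\xi u'$$
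are bounded.
This leaves boundedly many possibilities for $\sigma$ and $\gamma\sigma$ in $\Gamma$, and these determine $(x,\lambda,\xi)$ up to $2^n$ choices.
Consequently the number of bad orbits satisfying (\ref{tight}) is $\ll\vol(\cE_X)/\vol(\Omega_X)=o(X^d)$.
As $\ve$ was arbitrary, the theorem follows. \qed

\end{document}
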